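\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\def\dd{\mathrm{d}}
\def\Cc{\mathbb{C}}
\def\Dd{\mathbb{D}}
\def\Pp{\mathbb{P}}
\def\HH{\mathcal{H}}
\def\WW{\mathcal{W}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title[CROFTON'S FORMULA FOR COMPLEX HYPERBOLIC SPACES]{CROFTON'S FORMULA FOR COMPLEX HYPERBOLIC SPACES OF DIMENSIONS TWO AND THREE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct invariant measures on walls in the complex hyperbolic spaces of dimensions $2$ and $3$ such that the measure of the walls separating two points equals their distance up to a bounded error. Hence $PU(2,1)$, $PU(3,1)$ and their cocompact lattices act isometrically on $L_1$ with undistorted orbits. Dimensions $n\ge4$ remain open.
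\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec1}

Let $\Dd$ be the unit disc with the hyperbolic metric $\rho$, normalized by $\tanh\rho(0,a)=|a|$, and let $\HH$ be the set of its open half-planes. The classical Crofton formula states that $\HH$ carries a measure $m$, invariant under the isometries of $\Dd$, such that
\begin{equation}\label{eq1.1}
\rho(a,b)=\int_{\HH}|\chi(H,a)-\chi(H,b)|\,\dd m(H),\qquad a,b\in\Dd .
\end{equation}
Here $\chi(H,\cdot)$ is the indicator function of $H$. The same formula holds in every real hyperbolic space, see \cite{Ro}.

We study this formula for the complex hyperbolic space. This is the unit ball $B^n\subset\Cc^n$ with the metric $\theta$ given by
\begin{equation}\label{eq1.2}
\cosh^2\theta(z,w)=\frac{|1-(z,w)|^2}{(1-|z|^2)(1-|w|^2)},\qquad (z,w)=\sum\nolimits_i z_i\bar w_i .
\end{equation}
Its group of holomorphic isometries is $G=PU(n,1)$. For $n=1$ we recover $(\Dd,\rho)$.

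Let $G$ act on a $\sigma$-finite measure space $(\WW,\nu)$ preserving $\nu$. Let $E_s\subset B^n$, $s\in\WW$, be a measurable family of sets with $E_{gs}=gE_s$. If the integrals
\begin{equation}\label{eq1.3}
\psi(z,w)=\int_{\WW}|\chi(E_s,z)-\chi(E_s,w)|\,\dd\nu(s)
\end{equation}
are finite, we call $\psi$ an \emph{invariant wall metric}. Such metrics are the subject of the theory of spaces with measured walls \cite{RS,CMV,CDH}. Up to constants, they describe the growth of orbits for isometric actions on $L_1$-spaces and on median spaces.

Among the noncompact symmetric spaces of rank one, only the complex hyperbolic spaces are in doubt. In the real case the distance is itself a wall metric. In the quaternionic and octonionic cases all invariant wall metrics are bounded, by Kostant's property (T) \cite{Ko}. For $B^n$, $n\ge2$, the following is known.

(i) Faraut and Harzallah \cite{FH} proved that $\theta$ is of negative type. By the Gaussian construction of Robertson and Steger \cite{RS}, it follows that $\sqrt\theta$ is an invariant wall metric.

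(ii) Robertson \cite{Ro} looked for a Crofton formula in $B^n$ and obtained one involving horospheres, which is not of the form \eqref{eq1.3}. Chatterji and Dru\c tu \cite{CD} showed that $\theta$ itself is not a wall metric. The reason is that $B^n$ has no totally geodesic real hypersurfaces.

(iii) By the work of Delzant and Gromov \cite{DG} and of Delzant and Py \cite{DP}, cocompact lattices in $G$ do not act properly and cocompactly on CAT(0) cube complexes. So the discrete analogue of \eqref{eq1.3} fails for them.

The triangle inequality shows that an invariant wall metric grows at most linearly in $\theta$. The results above leave open whether linear growth occurs. To our knowledge, no invariant wall metric growing faster than $\sqrt\theta$ was known for any $n\ge2$. Our main result answers the question for $n=2$ and $n=3$.

\begin{theorem}\label{thm1.1}
For $n=2,3$ there is an invariant wall metric $\psi$ on $B^n$ such that
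\begin{equation}\label{eq1.4}
\theta\le\psi\le\theta+(\gamma_n-1)\log(1+\tanh\theta),\qquad \gamma_2=\frac52,\quad\gamma_3=\frac{11}2 .
\end{equation}
In particular, $\theta\le\psi\le\gamma_n\theta$ and $0\le\psi-\theta\le(\gamma_n-1)\log2$.
\end{theorem}

Thus Crofton's formula holds in these spaces up to a bounded error. By (ii), the error cannot be removed.

Let $\Lambda$ be a finitely generated group with word length $|\cdot|$. Its \emph{equivariant compression exponent} $\alpha^{\#}_p(\Lambda)$ is the supremum of those $\alpha$ for which $\Lambda$ has an affine isometric action on an $L_p$-space with $\|g\cdot0\|\ge c|g|^\alpha-C$, where $c>0$. For cocompact lattices in $G$, (i) gives $\alpha^{\#}_p\ge1/2$.

\begin{corollary}\label{cor1.1}
Let $n=2$ or $3$, and let $1\le p<\infty$. The group $G=PU(n,1)$ has a continuous affine isometric action on an $L_p$-space such that
\[
\|g\cdot0\|_p^p=\theta(0,g0)+O(1),\qquad g\in G .
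\]
Every cocompact lattice $\Lambda\subset G$ acts isometrically on an $L_1$-space, and hence on a median space, with quasi-isometrically embedded orbits. Moreover,
\[
\alpha^{\#}_p(\Lambda)=1/p,\qquad 1\le p\le2 .
\]
\end{corollary}

Theorem~\ref{thm1.1} follows from an exact identity, which holds in every dimension. Let $\Gamma\subset G$ be a torsion-free cocompact lattice and put $X=\Gamma\backslash B^n$. We call a nonconstant holomorphic map $F:B^n\to\Dd$ \emph{automorphic} if there is a homomorphism $\varphi:\Gamma\to PU(1,1)$ with
\begin{equation}\label{eq1.5}
F\circ a=\varphi(a)\circ F,\qquad a\in\Gamma .
\end{equation}
We write $\dd g$ for the $G$-invariant probability measure on $\Gamma\backslash G$. We also put
\[
\omega=-\frac{i}{2\pi}\,\partial\bar\partial\log(1-|z|^2),
\]
and denote this form by $\omega_1$ when $n=1$.

\begin{theorem}\label{thm1.2}
Every automorphic map $F:B^n\to\Dd$ satisfies the invariance principle
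\begin{equation}\label{eq1.6}
\log\cosh\theta(z,w)=\gamma(F)\int_{\Gamma\backslash G}\log\cosh\rho\big(F(gz),F(gw)\big)\,\dd g
\end{equation}
for all $z,w\in B^n$, where
\begin{equation}\label{eq1.7}
\gamma(F)=\frac{\int_X\omega^n}{\int_XF^*\omega_1\wedge\omega^{n-1}} .
\end{equation}
Furthermore,
\begin{equation}\label{eq1.8}
\psi(z,w)=\gamma(F)\int_{\Gamma\backslash G}\rho\big(F(gz),F(gw)\big)\,\dd g
\end{equation}
is an invariant wall metric, and it satisfies \eqref{eq1.4} with $\gamma(F)$ in place of $\gamma_n$.
\end{theorem}

Averaging over $\Gamma\backslash G$ is the standard way to induce an action from a lattice, see \cite{Sh}. Here it is applied to an action on the disc whose kernel is infinite, so a lower bound for \eqref{eq1.8} is not automatic. The bound comes from \eqref{eq1.6}. This identity in turn rests on the fact that $\log\cosh\theta$ is a multiple of Calabi's diastasis \cite{Ca}, which is compatible with holomorphic maps.

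It remains to supply automorphic maps.

\begin{proposition}\label{prop1.1}
For $n=2,3$ there is an automorphic map $F:B^n\to\Dd$ with $\gamma(F)=\gamma_n$.
\end{proposition}

The maps themselves are not new. Ball quotients fibred over hyperbolic curves were found by Livn\'e \cite{Li} and Hirzebruch \cite{Hi} for $n=2$, and the three-dimensional example comes from the work of Deraux \cite{De}. We derive both examples from the Deligne--Mostow theorem and compute the constants.

Theorem~\ref{thm1.1} is the combination of Theorem~\ref{thm1.2} and Proposition~\ref{prop1.1}. We know of no automorphic map for $n\ge4$, and we do not settle the problem in these dimensions. By Theorem~\ref{thm1.2}, a single such map would settle it in the given dimension.

One consequence of Crofton's formula does hold in all dimensions. Lyons \cite{Ly} used the formula to prove that real hyperbolic spaces have strong negative type. We have not found the complex case in the literature, and we include a short proof.

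\begin{proposition}\label{prop1.2}
Let $n\ge1$. Let $\sigma\ne0$ be a finite signed measure on $B^n$ with $\sigma(B^n)=0$ and $\int\theta(0,z)\,\dd|\sigma|(z)<\infty$. Then
\[
\iint\theta(z,w)\,\dd\sigma(z)\,\dd\sigma(w)<0 .
\]
\end{proposition}

Section~\ref{sec2} collects the facts on the ball and its quotients that we use. Theorem~\ref{thm1.2} and Corollary~\ref{cor1.1} are proved in Section~\ref{sec3}. Propositions~\ref{prop1.1} and~\ref{prop1.2} are proved in Sections~\ref{sec4} and~\ref{sec5}.

\section{The ball and its Deligne--Mostow quotients}\label{sec2}

The group $G$ is unimodular and acts transitively on $B^n$, preserving $\theta$ and $\omega$. The stabilizer of $0$ is $U(n)$. Since $\tanh\theta(0,z)=|z|$, the Schwarz lemma gives
\begin{equation}\label{eq2.1}
\rho\big(f(z),f(w)\big)\le\theta(z,w)
\end{equation}
for every holomorphic map $f:B^n\to\Dd$.

For fixed $w$, the functions $\log|1-(z,w)|$ and $\log|1-f(z)\overline{f(w)}|$ are pluriharmonic in $z$. Hence \eqref{eq1.2} implies
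\begin{equation}\label{eq2.2}
\frac i\pi\,\partial_z\bar\partial_z\log\cosh\theta(z,w)=\omega,\qquad
\frac i\pi\,\partial_z\bar\partial_z\log\cosh\rho\big(f(z),f(w)\big)=f^*\omega_1 .
\end{equation}
Neither right-hand side depends on $w$. We also use the elementary identity
\begin{equation}\label{eq2.3}
t=\log\cosh t+\log(1+\tanh t).
\end{equation}

The invariant volume form on $B^n$ has density proportional to $(1-|z|^2)^{-n-1}$. Therefore the canonical class of a compact quotient $X=\Gamma\backslash B^n$ is
\begin{equation}\label{eq2.4}
c_1(K_X)=(n+1)[\omega].
\end{equation}

We now recall the Deligne--Mostow construction. Let $\mu_1,\dots,\mu_{n+3}\in(0,1)$ be weights with sum $2$, such that no partial sum equals $1$. A tuple $(x_i)\in(\Pp^1)^{n+3}$ is \emph{stable} if
\[
\sum\nolimits_{i:\,x_i=x}\mu_i<1\qquad\text{for every }x\in\Pp^1 .
\]
The group $PGL_2(\Cc)$ acts freely on the stable tuples, and the quotient $Q$ is a compact complex manifold of dimension $n$. If $i\ne j$ and $\mu_i+\mu_j<1$, the equation $x_i=x_j$ defines a smooth divisor $D_{ij}\subset Q$. We put $k_{ij}=(1-\mu_i-\mu_j)^{-1}$ for such pairs.

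\begin{lemma}[Deligne--Mostow \cite{DM}; see also \cite{Th}]\label{lem2.1}
Suppose that all the numbers $k_{ij}$ are integers. Then there are a cocompact lattice $\Gamma_\mu\subset PU(n,1)$ and a holomorphic map $\Pi:B^n\to Q$ which identifies $Q$ with $\Gamma_\mu\backslash B^n$. The map $\Pi$ is unramified over the complement of the divisors $D_{ij}$. It has ramification index $k_{ij}$ along every component of $\Pi^{-1}(D_{ij})$.
\end{lemma}

We apply the lemma to the weights
\begin{equation}\label{eq2.5}
\begin{aligned}
n=2:&\quad \mu=\tfrac15(2,2,2,2,2), &&\quad k_{ij}=5;\\
n=3:&\quad \mu=\tfrac18(3,3,3,3,3,1), &&\quad k_{ij}=4,\quad k_{i6}=2\quad(i,j\le5).
\end{aligned}
\end{equation}
In both cases no partial sum equals $1$, and $\mu_i+\mu_j<1$ for all pairs. Any three of the first five weights have sum greater than $1$. Hence
\begin{equation}\label{eq2.6}
\text{no three of the points }x_1,\dots,x_5\text{ coincide in a stable tuple.}
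\end{equation}
We write $q=k_{12}$, so that $q=5$ for $n=2$ and $q=4$ for $n=3$.

\section{Proof of Theorem 1.2}\label{sec3}

\begin{proof}[Proof of the identity \eqref{eq1.6}]
By \eqref{eq1.5}, the distance $\rho(F(gz),F(gw))$ and the form $g^*F^*\omega_1$ depend only on the coset $\Gamma g$. Put
\[
k(z,w)=\int_{\Gamma\backslash G}\log\cosh\rho\big(F(gz),F(gw)\big)\,\dd g,
\qquad
\Omega=\int_{\Gamma\backslash G}g^*F^*\omega_1\,\dd g .
\]
The measure $\dd g$ is invariant under right translations. Hence $k(hz,hw)=k(z,w)$ and $h^*\Omega=\Omega$ for all $h\in G$.

A real $(1,1)$-form at the origin that is invariant under $U(n)$ is a multiple of $\omega$. Since $G$ is transitive, $\Omega=c\,\omega$ on $B^n$ for a constant $c$.

To find $c$, write $F^*\omega_1\wedge\omega^{n-1}=e\,\omega^n$. The function $e$ is nonnegative and $\Gamma$-invariant. It does not vanish identically, because $F$ is not constant. Evaluating $\Omega\wedge\omega^{n-1}$ at the origin, we get
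\[
c=\int_{\Gamma\backslash G}e(g0)\,\dd g=\frac{\int_Xe\,\omega^n}{\int_X\omega^n}=\frac1{\gamma(F)}>0 .
\]

By \eqref{eq1.2} the integrand defining $k$ is smooth, and $\Gamma\backslash G$ is compact. So we may differentiate under the integral sign. Applying \eqref{eq2.2} with $f=F\circ g$, we obtain
\[
\frac i\pi\,\partial_z\bar\partial_z\,k(z,w)=\Omega=c\,\omega .
\]
Consequently the function
\[
U(z)=k(z,0)-c\log\cosh\theta(z,0)
\]
is pluriharmonic on $B^n$. It is also $U(n)$-invariant, and $U(0)=0$. The mean value property on the circle $\{e^{it}z\}$ gives $U(z)=U(0)=0$.

This is \eqref{eq1.6} for $w=0$. Both sides of \eqref{eq1.6} are $G$-invariant, so the identity holds for all $w$.
\end{proof}

\begin{proof}[Proof of the bounds \eqref{eq1.4}]
Fix $z\ne w$. Write $\gamma=\gamma(F)$, $\theta=\theta(z,w)$ and $\rho_g=\rho(F(gz),F(gw))$. By \eqref{eq2.1}, we have $\rho_g\le\theta$ for all $g$.

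The function $\log\cosh t$ is convex and vanishes at $0$. Therefore
\[
\log\cosh\rho_g\le\frac{\log\cosh\theta}{\theta}\,\rho_g .
\]
We multiply by $\gamma$ and integrate. By \eqref{eq1.6} and \eqref{eq1.8}, this gives
\[
\log\cosh\theta\le\frac{\log\cosh\theta}{\theta}\,\psi(z,w),
\]
that is, $\theta\le\psi(z,w)$.

For the upper bound we apply \eqref{eq2.3} to $\rho_g$, then \eqref{eq1.6}, and then \eqref{eq2.3} to $\theta$:
\begin{align*}
\psi(z,w)&=\log\cosh\theta+\gamma\int_{\Gamma\backslash G}\log(1+\tanh\rho_g)\,\dd g\\
&\le\log\cosh\theta+\gamma\log(1+\tanh\theta)
=\theta+(\gamma-1)\log(1+\tanh\theta).
\end{align*}
This proves \eqref{eq1.4}. The two special cases in Theorem~\ref{thm1.1} follow from the inequality $\log(1+\tanh\theta)\le\min\{\theta,\log2\}$.
\end{proof}

\begin{proof}[Construction of the walls]
Let $\Gamma$ act on $G\times\HH$ by $a(g,H)=(ag,\varphi(a)H)$. This action is free and proper, so the quotient
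\[
\WW=\Gamma\backslash(G\times\HH)
\]
is a manifold. The action preserves the product of a Haar measure on $G$ and the measure $m$. We take the Haar measure for which a fundamental domain of $\Gamma$ has mass $\gamma(F)$, and we let $\nu$ be the induced measure on $\WW$.

The group $G$ acts on $\WW$ by $h[g,H]=[gh^{-1},H]$. This action preserves $\nu$, since $G$ is unimodular. For $s=[g,H]\in\WW$ we put
\[
E_s=\{z\in B^n:F(gz)\in H\}.
\]
By \eqref{eq1.5}, this set does not depend on the representative $(g,H)$. Clearly $E_{hs}=hE_s$, and the set $\{(s,z):z\in E_s\}$ is open.

In the integral \eqref{eq1.3} we integrate first over $H$ and use \eqref{eq1.1}. The result is \eqref{eq1.8}. Thus $\psi$ is an invariant wall metric, and Theorem~\ref{thm1.2} is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1.1}]
We take $F$ from Proposition~\ref{prop1.1}. Put $\chi_z(s)=\chi(E_s,z)$, and let $(T_hu)(s)=u(h^{-1}s)$. The operators $T_h$ form a strongly continuous isometric representation of $G$ on $L_p(\WW,\nu)$, and $T_h\chi_z=\chi_{hz}$.

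The difference $\chi_z-\chi_w$ takes only the values $0$ and $\pm1$, so
\[
\|\chi_z-\chi_w\|_p^p=\psi(z,w).
\]
It follows that
\[
h\cdot u=T_hu+\chi_{h0}-\chi_0
\]
is a continuous affine isometric action with $\|h\cdot0\|_p^p=\psi(0,h0)$. By \eqref{eq1.4}, this equals $\theta(0,h0)+O(1)$.

For a cocompact lattice $\Lambda$, the orbit map $\Lambda\to B^n$ is a quasi-isometry. This gives the assertion on $L_1$, which is a median space, and the bound $\alpha_p^{\#}(\Lambda)\ge1/p$.

The opposite bound is trivial for $p=1$. For $1<p\le2$ it is a theorem of Naor and Peres \cite{NP}: every finitely generated nonamenable group satisfies $\alpha_p^{\#}\le1/p$.
\end{proof}

\section{Proof of Proposition 1.1}\label{sec4}

Throughout this section $\mu$ is one of the weight systems \eqref{eq2.5}. Let $C$ be the projective Fermat curve with affine equation $u^q+v^q=1$. Its genus is $6$ for $q=5$ and $3$ for $q=4$, so its universal cover is $\Dd$.

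Write $[ij]$ for the determinant of the homogeneous coordinates of $x_i$ and $x_j$. Consider the cross ratio
\[
\lambda=\frac{[12][34]}{[13][24]},\qquad 1-\lambda=\frac{[14][23]}{[13][24]} .
\]
By \eqref{eq2.6}, its numerator and denominator have no common zero among stable tuples. Hence $\lambda:Q\to\Pp^1$ is a holomorphic map. Its fibres over $0$, $1$ and $\infty$ are the reduced divisors
\begin{equation}\label{eq4.1}
D_{12}+D_{34},\qquad D_{14}+D_{23},\qquad D_{13}+D_{24}.
\end{equation}

\begin{lemma}\label{lem4.1}
There are a torsion-free subgroup $\Gamma\subset\Gamma_\mu$ of finite index and a $\Gamma$-invariant holomorphic map $f:B^n\to C$ such that $u^q\circ f=\lambda\circ\Pi$.
\end{lemma}

\begin{proof}
Put $\ell=\lambda\circ\Pi$. By Lemma~\ref{lem2.1} and \eqref{eq4.1}, all components of the zero and polar divisors of $\ell$ and of $1-\ell$ have multiplicity $q$.

The rings of germs of holomorphic functions are factorial, and their units have $q$th roots. Hence $\ell$ and $1-\ell$ have meromorphic $q$th roots near every point. Two local roots differ by a constant root of unity. Since $B^n$ is simply connected, there are global meromorphic functions $u,v$ with
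\[
u^q=\ell,\qquad v^q=1-\ell .
\]

A meromorphic function with holomorphic $q$th power is holomorphic. Thus $u$ and $v$ are holomorphic where $\ell\ne\infty$, while $1/u$ and $v/u$ are holomorphic where $\ell\ne0$. So $f=(u:v:1)$ is a holomorphic map from $B^n$ to $C$.

The function $\ell$ is $\Gamma_\mu$-invariant, so every element of $\Gamma_\mu$ multiplies $u$ and $v$ by $q$th roots of unity. Hence a subgroup of finite index fixes both functions. By Selberg's lemma it contains a torsion-free subgroup $\Gamma$ of finite index.
\end{proof}

The map $f$ is not constant, because $\lambda$ is not. We lift it to a holomorphic map $F:B^n\to\Dd$. For $a\in\Gamma$, the map $F\circ a$ is another lift of $f$. It therefore equals $\varphi(a)\circ F$ for a unique deck transformation $\varphi(a)$ of $\Dd\to C$. Thus $F$ is automorphic.

It remains to compute $\gamma(F)$. We identify divisors on $Q$ with their rational cohomology classes. The tangent bundle of the $i$th factor of $(\Pp^1)^{n+3}$ descends to a line bundle $T_i$ on $Q$. Put $h_i=\frac12c_1(T_i)$.

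The invariant section $(x_i-x_j)^2\,\partial_{x_i}\otimes\partial_{x_j}$ of $T_i\otimes T_j$ has divisor $2D_{ij}$. Moreover, $T_i$ and $T_j$ are isomorphic on $D_{ij}$, so that $(h_i-h_j)D_{ij}=0$. The tangent bundle of $Q$ is the quotient of $\bigoplus_iT_i$ by the adjoint bundle, whose determinant is trivial. These three facts give
\begin{equation}\label{eq4.2}
D_{ij}=h_i+h_j,\qquad h_i^2=h_j^2,\qquad c_1(K_Q)=-2\sum\nolimits_ih_i .
\end{equation}

\begin{lemma}\label{lem4.2}
Let $L=\sum_i\mu_ih_i$. Then
\begin{equation}\label{eq4.3}
\gamma(F)=\frac{2q}{q-3}\cdot\frac{L^n}{(D_{12}+D_{34})\,L^{n-1}} .
\end{equation}
\end{lemma}

\begin{proof}
We keep the notation $\Pi$ and $f$ for the induced maps on $X=\Gamma\backslash B^n$. Since $1-k_{ij}^{-1}=\mu_i+\mu_j$, the ramification formula and \eqref{eq4.2} give
\[
c_1(K_X)=\Pi^*\Big(-2\sum_ih_i+\sum_{i<j}(\mu_i+\mu_j)(h_i+h_j)\Big).
\]
The coefficient of $h_i$ here is
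\[
-2+(n+2)\mu_i+(2-\mu_i)=(n+1)\mu_i .
\]
Comparing with \eqref{eq2.4}, we obtain $[\omega]=\Pi^*L$.

The canonical bundle of $C$ has degree $q(q-3)$. So \eqref{eq2.4} with $n=1$ gives $\int_C\omega_1=q(q-3)/2$. The map $u^q:C\to\Pp^1$ has degree $q^2$. Hence $[\omega_1]$ is $(q-3)/(2q)$ times the pullback of the class of a point. By Lemma~\ref{lem4.1} and \eqref{eq4.1},
\[
[F^*\omega_1]=\frac{q-3}{2q}\,\Pi^*(D_{12}+D_{34}).
\]
We substitute both classes into \eqref{eq1.7}. The degree of $\Pi$ cancels, and \eqref{eq4.3} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop1.1}]
Let $P$ be the common value of the classes $h_i^2$, and put $S=h_1+\dots+h_5$. Intersection numbers on $Q$ are invariant under permutations of the first five indices. By \eqref{eq2.6}, the divisors $D_{12}$ and $D_{13}$ are disjoint. By \eqref{eq4.2}, this gives
\begin{equation}\label{eq4.4}
P+h_1h_2+h_1h_3+h_2h_3=0 .
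\end{equation}

\emph{The case $n=2$.} The divisors $D_{12}$ and $D_{34}$ meet transversally in a single point, the class of the tuple $(0,0,1,1,\infty)$. Hence $4h_1h_2=1$, and \eqref{eq4.4} gives $P=-3/4$. Therefore
\[
h_1S=P+4h_1h_2=\frac14,\qquad S^2=\frac54 .
\]
Since $L=\frac25S$, we find $L^2=1/5$ and $(D_{12}+D_{34})L=2/5$. With $q=5$, formula \eqref{eq4.3} yields $\gamma(F)=5/2$.

\emph{The case $n=3$.} Multiplying \eqref{eq4.4} by $h_1$, by $h_4$ and by $h_6$, we get
\[
3Ph_1+h_1h_2h_3=0,\qquad Ph_1+3h_1h_2h_3=0,\qquad Ph_6+3h_1h_2h_6=0 .
\]
The first two equations give $Ph_1=h_1h_2h_3=0$. Thus all cubic monomials in $h_1,\dots,h_5$ vanish, and so do the monomials $h_ih_6^2=Ph_i$ with $i\le5$.

The divisors $D_{12}$, $D_{34}$, $D_{56}$ meet transversally in a single point, the class of $(0,0,1,1,\infty,\infty)$. Hence $4h_1h_2h_6=1$, and the third equation gives $Ph_6=-3/4$. Therefore
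\[
h_6^3=-\frac34,\qquad h_1Sh_6=Ph_6+4h_1h_2h_6=\frac14,\qquad S^2h_6=\frac54 .
\]
Since $8L=3S+h_6$, we find
\[
(8L)^3=27S^2h_6+h_6^3=33,\qquad (D_{12}+D_{34})(8L)^2=24\,h_1Sh_6=6 .
\]
With $q=4$, formula \eqref{eq4.3} yields
\[
\gamma(F)=8\cdot\frac{33/512}{6/64}=\frac{11}2 .
\]
This proves Proposition~\ref{prop1.1}, and with it Theorem~\ref{thm1.1}.
\end{proof}

\section{Proof of Proposition 1.2}\label{sec5}

For $t>0$ put
\[
I_t=\iint\cosh^{-2t}\theta(z,w)\,\dd\sigma(z)\,\dd\sigma(w).
\]
We have the expansion
\[
(1-(z,w))^{-t}=\sum\nolimits_\alpha a_\alpha z^\alpha\bar w^\alpha
\]
over multi-indices $\alpha$, with all $a_\alpha>0$. The corresponding series of absolute values is at most $(1-|z||w|)^{-t}$. Also $(1-|z|^2)(1-|w|^2)\le(1-|z||w|)^2$. So we may expand \eqref{eq1.2} and integrate term by term, which gives
\[
I_t=\sum_{\alpha,\beta}a_\alpha a_\beta\,\Big|\int(1-|z|^2)^t\,z^\alpha\bar z^\beta\,\dd\sigma(z)\Big|^2 .
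\]
Polynomials in $z,\bar z$ are dense among continuous functions on the closed ball, and $\sigma\ne0$. Hence $I_t>0$ for every $t>0$.

As $t\to0$, the functions $(1-\cosh^{-2t}\theta)/(2t)$ tend to $\log\cosh\theta$, and they lie between $0$ and $\theta$. Since $\sigma(B^n)=0$, dominated convergence gives
\[
\iint\log\cosh\theta\;\dd\sigma\,\dd\sigma=-\lim_{t\to0}\frac{I_t}{2t}\le0 .
\]

The Taylor series of $\log(1+\sqrt{1-y})$ at $y=\cosh^{-2}\theta$ reads
\[
\log(1+\tanh\theta)=\log2-\sum_{j\ge1}\binom{2j}{j}\frac{\cosh^{-2j}\theta}{2j\,4^j},
\]
and it converges uniformly. Combining the last two formulas with \eqref{eq2.3}, we obtain
\[
\iint\theta\;\dd\sigma\,\dd\sigma\le-\frac14I_1<0 .
\]
This proves Proposition~\ref{prop1.2}. \qed

\end{document}
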